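# GREENBERG'S CONJECTURE AT THE EISENSTEIN PRIMES 2 AND 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg conjectured that an elliptic curve over $\mathbf Q$ with cotorsion Selmer group over the cyclotomic $\mathbf Z_p$-extension is isogenous to a curve with $\mu=0$. We prove this for $p=2$ and $p=3$ whenever $E[p]$ is not absolutely irreducible, in particular for all curves with a rational $p$-isogeny. For good ordinary or multiplicative reduction we also compute $\mu$ for every curve in the isogeny class. The last section surveys earlier work and the cases that are not settled here.

## §0. Introduction

Let $E$ be an elliptic curve over $\mathbf Q$, and $\mathbf Q_\infty$ the cyclotomic $\mathbf Z_p$-extension. The Pontryagin dual $X(E)$ of the $p^\infty$-Selmer group of $E$ over $\mathbf Q_\infty$ is a finitely generated module over the Iwasawa algebra. If it is torsion, its $\mu$-invariant vanishes exactly when it is finitely generated over $\mathbf Z_p$.

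This invariant can be positive, and it changes under $p$-isogenies. Conjecture 1.11 of [Gr] says that if $X(E)$ is torsion, then $\mu=0$ for some curve isogenous to $E$ over $\mathbf Q$. The choice of the curve matters only when $E[p]$ is reducible, that is, at the Eisenstein primes.

We prove the conjecture at the Eisenstein primes $2$ and $3$, with no condition on the conductor, the rank or the kernel of the isogeny (Theorem 2.1.1). We do not settle it for $p\ge5$.

In §1 we show, using elementary matrices over $\mathbf Z[1/p]$, that the values of the Mazur–Swinnerton-Dyer measure generate all periods of $\Gamma_1(N)$. In §2 this is transferred to Selmer groups by means of Kato's zeta elements. No factor $p$ may be lost in the transfer, either in changing the Galois lattice or, for $p=2$, at the real places. In §3 we describe the history of the problem, the sources of the method and what remains to be done. That section can be read independently of the proofs.

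## §1. Elementary matrices and modular symbols

**1.1. The group $G$.** Fix a prime $p$ and an integer $M\ge1$ prime to $p$. Put
$$G=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL(2,\mathbf Z[1/p])\ \Big|\ c\equiv0,\ a\equiv d\equiv1 \bmod M\right\}.$$
We use the following special case of a theorem of Vaserstein [Va], whose proof was corrected by Liehl [Li].

**1.1.1. Theorem.** *$G$ is generated by the matrices $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\in\mathbf Z[1/p]$ and $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ with $c\in M\mathbf Z[1/p]$.*

Denote by $g_1,g_2$ the columns of $g$, and by $e$ the first column of the identity matrix.

**1.1.2. Lemma.** *Let $C$ be an abelian group, and let $\varphi:\mathbf P^1(\mathbf Q)^2\to C$ satisfy $\varphi(r,r')+\varphi(r',r'')=\varphi(r,r'')$. Suppose that there are $C$-valued functions $b_1,b_2$ of a column such that*
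$$\varphi(g\infty,g0)=b_2(g_2)-b_1(g_1)\qquad\text{for all }g\in G.$$
*Then $\varphi(\infty,g\infty)=b_1(g_1)-b_1(e)$ for all $g\in G$.*

**Proof.** By hypothesis,
$$\varphi(\infty,g\infty)-b_1(g_1)=\varphi(\infty,g0)-b_2(g_2).$$
The left side depends only on $g_1$, so it is invariant under right multiplication of $g$ by upper unipotent elements of $G$. The right side depends only on $g_2$, so it is invariant under lower unipotent ones. By 1.1.1 both sides are constant. ∎

**1.2. Modular symbols.** Call $E$ *$p$-ordinary* if it has good ordinary or multiplicative reduction at $p$. Let $E$ be such a curve, $N$ its conductor, and $f=\sum a_nq^n$ its newform [BCDT]. Then $N=M$ or $N=Mp$ with $p\nmid M$. Put $\kappa=1$ in the first case and $\kappa=0$ in the second. Let $\alpha\in\mathbf Z_p^\times$ be the unit root of $x^2-a_px+\kappa p$.

We recall the standard facts from [MSD] and [MTT]. The symbols
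$$\{r,r'\}=2\pi i\int_r^{r'}f(z)\,dz,\qquad r,r'\in\mathbf P^1(\mathbf Q),$$
are $\Gamma_0(N)$-invariant. They span a lattice $\Pi\subset\mathbf C$, which is commensurable with the Néron lattice of $E$. We have $\{\infty,-r\}=\overline{\{\infty,r\}}$ and
$$a_p\{\infty,r\}=\sum_{b=0}^{p-1}\Big\{\infty,\frac{r+b}p\Big\}+\kappa\{\infty,pr\}.\tag{1.1}$$
Hence the formula
$$\nu(a+p^m\mathbf Z_p)=\alpha^{-m}\Big\{\infty,\frac a{p^m}\Big\}-\kappa\,\alpha^{-m-1}\Big\{\infty,\frac a{p^{m-1}}\Big\},\qquad p\nmid a,\ m\ge1,\tag{1.2}$$
defines a measure on $\mathbf Z_p^\times$ with values in $\Pi\otimes\mathbf Z_p$.

Let $\Pi_1\subset\Pi$ be the lattice of periods $\{\infty,\gamma\infty\}$ with $\gamma\in\Gamma_1(N)$.

**1.2.1. Theorem.** *The $\mathbf Z_p$-module $W$ spanned by the values of $\nu$ contains $\Pi_1\otimes\mathbf Z_p$.*

**Proof.** Let $\varphi(r,r')$ be the class of $\{r,r'\}$ in $C=(\Pi\otimes\mathbf Z_p)/W$, and put $h=\varphi(\infty,0)$. We must show that $\varphi(\infty,\gamma\infty)=0$ for $\gamma\in\Gamma_1(N)$. Note that $\Gamma_1(N)\subset G$. A nonzero column will also stand for the cusp that it represents.

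Let $\xi,\eta$ be primitive integral columns with $N\mid\xi_2$ and $\det(\xi,\eta)=p^n$. Then $\xi$ is the first column of an element of $\Gamma_0(N)$. Applying the inverse of this element, we get
$$\varphi(\xi,\eta)=\varphi(\infty,b/p^n),\qquad\text{with } b\in\mathbf Z,\text{ and } p\nmid b\text{ if }n\ge1.\tag{1.3}$$

For $g\in G$ write $g_1=p^x\xi$ and $g_2=p^y\eta$, with $\xi,\eta$ primitive integral columns. Then $M\mid\xi_2$, and $\det(\xi,\eta)=p^n$ with $n=-x-y\ge0$.

(A) *Good reduction.* By (1.2) and induction, $\varphi(\infty,b/p^n)=\alpha^{-n}h$ for $p\nmid b$. Relation (1.1) at $r=0$ becomes
$$(\alpha+p\alpha^{-1})h=2h+(p-1)\alpha^{-1}h,$$
that is, $(\alpha^{-1}-1)^2h=0$. Put $h'=(\alpha^{-1}-1)h$. The binomial formula gives $\alpha^{-n}h=h+nh'$. By (1.3),
$$\varphi(g\infty,g0)=(h-yh')-xh'.$$
So Lemma 1.1.2 applies with $b_1(g_1)=xh'$. For $g\in\Gamma_1(N)$ we have $x=0$, and the assertion follows.

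(B) *Multiplicative reduction.* Now $\alpha=\pm1$, and $\varphi(\infty,b/p^n)=0$ for $p\nmid b$, $n\ge1$. Relation (1.1) at $r=0$ gives $\alpha h=h$. Put $I(\xi)=1$ if $p\mid\xi_2$, and $I(\xi)=0$ otherwise. We claim that
$$\varphi(g\infty,g0)=\big(I(\xi)-I(\eta)\big)h.\tag{1.4}$$

If $I(\xi)=1$, then $n=0$ exactly when $I(\eta)=0$, and (1.4) follows from (1.3).

If $I(\xi)=0$, take an Atkin–Lehner matrix $w=\left(\begin{smallmatrix}p&k\\N&pl\end{smallmatrix}\right)$ with $pl-Mk=1$. Since $f|w=-\alpha f$, we have $\varphi(\xi,\eta)=-\alpha\,\varphi(w\xi,w\eta)$. The column $w\xi$ is primitive, and its second entry is divisible by $N$. There are two subcases.

If $I(\eta)=0$, then $w\eta$ is primitive and $\det(w\xi,w\eta)=p^{n+1}$. So $\varphi(\xi,\eta)=0$ by (1.3).

If $I(\eta)=1$, then $n=0$, and $w\eta=p\eta'$ with $\eta'$ integral and $\det(w\xi,\eta')=1$. So $\varphi(\xi,\eta)=-\alpha h=-h$.

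This proves (1.4). Lemma 1.1.2 now applies with $b_1(g_1)=-I(\xi)h$, and this function is constant on $\Gamma_1(N)$. ∎

**1.3. The $p$-adic $L$-functions.** Write $\mathbf Z_p^\times=\Delta\times U$, where $\Delta$ is the torsion subgroup and $U=1+2p\mathbf Z_p$. Put $\Lambda=\mathbf Z_p[[U]]$. For $\mathcal L\in\mathbf Q\otimes\Lambda$, let $\mu(\mathcal L)$ be the supremum of the integers $j$ with $\mathcal L\in p^j\Lambda$. We fix embeddings of $\overline{\mathbf Q}$ into $\mathbf C$ and $\overline{\mathbf Q}_p$.

Let $\mathrm{pr}^+=\mathrm{Re}$ and $\mathrm{pr}^-=i\,\mathrm{Im}$. For $s=\pm1$, let $\Omega^s(E)$ generate the image of the Néron lattice of $E$ under $\mathrm{pr}^s$. Up to sign, $2\Omega^+(E)$ is the integral of the Néron differential over the whole of $E(\mathbf R)$.

The measure $\nu^s=\mathrm{pr}^s(\nu)/\Omega^s(E)$ is bounded and $\mathbf Q_p$-valued, and $\nu^s(-A)=s\,\nu^s(A)$. For a character $\varepsilon:\Delta\to\{\pm1\}$ put $s=\varepsilon(-1)$. Define $\mathcal L(E,\varepsilon)\in\mathbf Q\otimes\Lambda$ to be the measure
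$$A\longmapsto\sum_{\delta\in\Delta/\pm1}\varepsilon(\delta)\,\nu^s(\delta A),\qquad A\subset U.$$
Let $\psi\ne1$ be a character of $U$ of finite order, and let $\chi=\varepsilon\psi$ have conductor $p^m$. Birch's formula reads
$$\psi\big(\mathcal L(E,\varepsilon)\big)=\alpha^{-m}\,\frac{\tau(\chi)\,L(f,\bar\chi,1)}{2\,\Omega^s(E)},\qquad\tau(\chi)=\sum_a\chi(a)e^{2\pi ia/p^m}.\tag{1.5}$$

Let $E_1$ be the $X_1(N)$-optimal curve in the isogeny class of $E$. Its Néron lattice is $c_1\Pi_1$, where the Manin constant $c_1$ is a nonzero integer ([St], Theorem 1.6).

**1.3.1. Corollary.** *If $p\le3$, then $\mu(\mathcal L(E_1,\varepsilon))\le0$ for both characters $\varepsilon$. If $p=5$, this holds for at least one of the two even characters.*

**Proof.** By 1.2.1, the values of $\nu^s$ for $E_1$ span a module containing $c_1^{-1}\mathbf Z_p\supset\mathbf Z_p$. If $p\le3$, then $\Delta=\{\pm1\}$, and $\mathcal L(E_1,\varepsilon)$ is the restriction of $\nu^s$ to $U$. Its values span the same module as those of $\nu^s$. If $p=5$, the restriction of $\nu^+$ to each coset of $U$ is a translate of the half sum or the half difference of the two even $L$-functions. ∎

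## §2. Zeta elements and Selmer groups

**2.1. Notation and results.** Identify $\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)$ with $\mathbf Z_p^\times$, so that $\mathbf Q_\infty$ is the fixed field of $\Delta$. Let $\mathbf Q_n$ be its layer of degree $p^n$, with group $U_n=U/U^{p^n}$. Let $k_n$ be the completion of $\mathbf Q_n$ at $p$, and $k_\infty=\bigcup k_n$. Put $u=1+2p$, and denote by $[u]\in\Lambda$ the corresponding group element.

Let $R$ be the localization of $\Lambda$ at $p\Lambda$. It is a discrete valuation ring with uniformizer $p$. For a finitely generated $\Lambda$-module $X$, let $\mu(X)$ be the length of $X_R=X\otimes_\Lambda R$. It is finite exactly when $X$ is torsion, and it is then the usual $\mu$-invariant.

Let $B$ be an elliptic curve over $\mathbf Q$. The module $X(B)$ is dual to the classical Selmer group, with local conditions at all places, the real ones included. At each place not above $p$ the Kummer image in the cohomology of $B[p^\infty]$ is zero. Thus the Selmer classes that are trivial at $p$ are trivial everywhere locally. They form the *fine Selmer group*, whose dual we call $Y(B)$. Put
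$$Z(B)=\big(B(k_\infty)\otimes\mathbf Q_p/\mathbf Z_p\big)^\vee=\mathrm{Hom}\big(B(k_\infty),\mathbf Z_p\big).$$
By definition there is an exact sequence
$$Z(B)\to X(B)\to Y(B)\to0.\tag{2.1}$$

For a $p$-ordinary curve $E$, let $\hat E$ be its formal group over $\mathbf Z_p$. It has height one. Following [Gr], call a subgroup of $E[p^\infty]$ *ramified* if it lies in $\hat E[p^\infty]$. Call it *odd* if it lies in $(T_pE)^-\otimes\mathbf Q_p/\mathbf Z_p$, where the minus sign refers to complex conjugation. Let $p^{m(E)}$ be the largest order of a $G_{\mathbf Q}$-stable cyclic subgroup that is both ramified and odd.

**2.1.1. Theorem.** *Let $p=2$ or $3$. Let $E/\mathbf Q$ be an elliptic curve such that $E[p]$ is not absolutely irreducible.*

*(i) If $X(E)$ is torsion, then $\mu(X(E'))=0$ for some curve $E'$ isogenous to $E$ over $\mathbf Q$.*

*(ii) If $E$ is $p$-ordinary, one can take $E'=E_1$. Moreover,*
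$$\mu(X(E))=\mu(\mathcal L(E,1))=m(E).$$
*This number is at most $4$ for $p=2$, and at most $2$ for $p=3$.*

We will deduce this from 1.3.1 and the following inequality, which holds at every prime.

**2.1.2. Theorem.** *Let $E$ be $p$-ordinary, $\varepsilon:\Delta\to\{\pm1\}$ a character, and $B$ the twist of $E$ by $\varepsilon$. Then $\mathcal L(E,\varepsilon)\in\Lambda$, and*
$$\mu(X(B))\le\mu(Y(B))+\mu(\mathcal L(E,\varepsilon)).$$

The data $E,\varepsilon,B$ and $s=\varepsilon(-1)$ are fixed in 2.2–2.5.

**2.2. Zeta elements.** Put
$$T(E)=H^1_{\text{ét}}(E_{\overline{\mathbf Q}},\mathbf Z_p(1))=\mathrm{Hom}(E[p^\infty],\mu_{p^\infty}),\qquad V=\mathbf Q\otimes T(E).$$
We identify $V(-1)$ with $H^1(E(\mathbf C),\mathbf Q_p)$, on which complex conjugation acts by an involution $\iota$. Let $S$ consist of $\infty$ and the primes dividing $pN$. For a number field $K$ unramified outside $S$, write $H^1_S(K,\cdot)$ for the cohomology of the Galois group of its maximal extension unramified outside $S$.

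For a $G_{\mathbf Q}$-stable lattice $T\subset V$ put $T_\varepsilon=T\otimes\varepsilon$, and
$$\widetilde{\mathbf H}(T)=\varprojlim H^1_S(\mathbf Q(\mu_{p^m}),T),\qquad\mathbf H(T_\varepsilon)=\varprojlim H^1_S(\mathbf Q_n,T_\varepsilon).$$
These modules have no $p$-torsion, because the groups $H^0(\cdot,T/pT)$ have inverse limit zero under the norm maps. Since $T$ has no nonzero invariants over a number field, inflation–restriction gives an isomorphism
$$\mathbf H(T_\varepsilon)\xrightarrow{\ \sim\ }\{x\in\widetilde{\mathbf H}(T)\mid\delta x=\varepsilon(\delta)x\text{ for all }\delta\in\Delta\}.\tag{2.2}$$
This holds for $p=2$ as well.

If $H$ is one of these modules, call $x\in\mathbf Q\otimes H$ *almost integral for $H$* if $\theta x\in H$ for some $\theta\in\Lambda\setminus p\Lambda$. Observe that a finite $\Lambda$-module is killed by a power of $[u]-1$, which is such a $\theta$.

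Let $\omega$ be a Néron differential of $E$. The $s$-component of its cohomology class is $\Omega^s(E)\beta_E$, where $\beta_E$ generates $H^1(E(\mathbf C),\mathbf Z)^{\iota=s}$.

The next statement is contained in Theorems 12.5(1) and 12.6 of [Ka], taken in weight 2 and twisted by $\mathbf Z_p(1)$. Those two results impose no condition on $p$ or on $E[p]$.

**2.2.1. Theorem (Kato).** *There is a $\mathbf Q_p$-linear map $\beta\mapsto z_\beta$ from $V(-1)$ to $\mathbf Q\otimes\widetilde{\mathbf H}(T(E))$ with the following properties.*

*(i) The element $-1\in\Delta$ sends $z_\beta$ to $z_{\iota\beta}$.*

*(ii) The dual exponential of the $m$-th component of $z_{\beta_E}$ is $e_m\omega$ with $e_m\in\mathbf Q(\mu_{p^m})$. For each primitive character $\chi$ modulo $p^m$ with $m\ge1$ and $\chi(-1)=s$,*
$$\sum_\sigma\chi(\sigma)\,\sigma(e_m)=L(f,\chi,1)/\Omega^s(E).$$

*(iii) There is a $G_{\mathbf Q}$-stable lattice $T_\bullet\subset V$ such that $z_\beta$ is almost integral for $\widetilde{\mathbf H}(T_\bullet)$ whenever $\beta\in T_\bullet(-1)$.*

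The lattice $T_\bullet$ comes from the integral cohomology of the open curve $Y_1(N)$. In general it is not proportional to the lattice of $E_1$.

For any stable lattice $T$, choose a generator $\beta$ of $T(-1)^{\iota=s}$ and put
$$y(T)=\sum_{\delta\in\Delta/\pm1}\varepsilon(\delta)\,\delta z_\beta.$$
By (i) and (2.2) this is an element of $\mathbf Q\otimes\mathbf H(T_\varepsilon)$, well defined up to $\mathbf Z_p^\times$. For $p=2$ it is important to descend by (2.2), because corestriction would give $2y(T)$.

Because of the Tate twist, $T(-1)^{\iota=s}$ corresponds to the sublattice $T_\varepsilon^-$ of $T_\varepsilon$ on which complex conjugation acts by $-1$.

**2.3. Change of lattice.** We now show that almost integrality does not depend on the lattice.

**2.3.1. Lemma.** *Let $T'\subset T$ be stable lattices with $[T:T']=p$ and $T_\varepsilon^-\subset T'_\varepsilon$. Then $\mathbf H(T'_\varepsilon)$ has finite index in $\mathbf H(T_\varepsilon)$.*

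**Proof.** Put $C=T_\varepsilon/T'_\varepsilon$. It suffices to bound, independently of $n$, the order of the image of $H^1_S(\mathbf Q_n,T_\varepsilon)$ in $H^1_S(\mathbf Q_n,C)$. Recall that in a cyclotomic tower the number of finite places above $S$ is bounded.

(A) *$p$ odd.* Complex conjugation acts trivially on $C$. So $C=\mu_p\otimes\rho$ with $\rho$ an odd character. The field $F=\mathbf Q(C,\mu_p)$ is abelian of degree prime to $p$. Restriction embeds $H^1_S(\mathbf Q_n,C)$ into the minus part of $H^1_S(F\mathbf Q_n,\mu_p)$.

By Kummer theory, $H^1_S(F\mathbf Q_n,\mu_p)$ is an extension of the $p$-torsion of the $S$-class group by the $S$-units modulo $p$-th powers. The first group is bounded by the Ferrero–Washington theorem [FW]. The minus part of the second is bounded, because $F\mathbf Q_n$ is a CM field with boundedly many finite places above $S$.

(B) *$p=2$.* Here $C=\mu_2$. At a real place, $H^1(\mathbf R,T_\varepsilon)$ is a quotient of $T_\varepsilon^-$, so it maps to zero in $H^1(\mathbf R,C)$. This holds at every real place, since $T'$ is $G_{\mathbf Q}$-stable. Thus the image consists of square classes of totally positive elements of $\mathbf Q_n$ with even valuation outside $S$.

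By Weber's theorem [We], $\mathbf Q_n$ has odd class number, and its totally positive units are squares. Hence such a square class is determined by the parities of its valuations at the finite places above $S$. ∎

**2.3.2. Proposition.** *For every stable lattice $T$, the element $y(T)$ is almost integral for $\mathbf H(T_\varepsilon)$.*

**Proof.** For $T_\bullet$ this follows from 2.2.1(iii) and (2.2). The assertion is unchanged when $T$ is scaled. This settles the case of irreducible $E[p]$, where all stable lattices are proportional.

In the reducible case we may assume $T\subset T_\bullet$. The two lattices are then joined by a chain of stable lattices with successive indices $p$. Let $T''\subset T'$ be one step, and suppose the assertion known for $T'$.

If $(T''_\varepsilon)^-=p\,(T'_\varepsilon)^-$, then $y(T'')=p\,y(T')$, and we use the inclusion $p\mathbf H(T'_\varepsilon)\subset\mathbf H(T''_\varepsilon)$. Otherwise $(T''_\varepsilon)^-=(T'_\varepsilon)^-$. Then $y(T'')=y(T')$, and we use Lemma 2.3.1. ∎

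**2.4. Local points.** We need an upper bound for the size of $Z(B)$, and a supply of explicit points.

**2.4.1. Lemma.** *The $R$-module $Z(B)_R$ is cyclic.*

**Proof.** Let $\overline{\mathfrak m}$ be the maximal ideal of the ring of integers of $\overline{\mathbf Q}_p$. The subgroup $\hat E(\overline{\mathfrak m})\otimes\varepsilon$ of $B(\overline{\mathbf Q}_p)$ is $p$-divisible, and its torsion subgroup $D$ is isomorphic to $\mathbf Q_p/\mathbf Z_p$. Its $k_n$-rational points have finite index in $B(k_n)$. So the Kummer image of $B(k_\infty)\otimes\mathbf Q_p/\mathbf Z_p$ lies in the image of $H^1(k_\infty,D)$. Therefore $Z(B)$ is a subquotient of $H=H^1(k_\infty,D)^\vee$.

The module $H/pH$ embeds into $H^1(k_\infty,D[p])^\vee$. The $U^{p^n}$-invariants of $H^1(k_\infty,D[p])$ form a quotient of $H^1(k_n,D[p])$. By the local Euler characteristic formula, the latter group has dimension at most $p^n+2$. Hence $H$ is finitely generated, and $H/pH$ has rank at most one over $\Lambda/p\Lambda$. By Nakayama's lemma $H_R$ is cyclic, and so are all its subquotients. ∎

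Put $\theta_0=([u]-1)([u]-u)$ and $\theta_0^*=([u]^{-1}-1)([u]^{-1}-u)$. Neither lies in $p\Lambda$.

**2.4.2. Lemma.** *Let $\zeta$ be a root of unity of order $p^m$. There is a point $P$ of $\hat E$ over $\mathbf Q_p(\zeta)$ such that*
$$\log_\omega P\in\theta_0\zeta+\mathbf Q_p(\zeta^p).$$

**Proof.** We use two facts on formal groups ([Ho], §§2–3; [Ha], §2.2). First, the logarithm $\ell(t)$ of a formal group of height one over $\mathbf Z_p$ satisfies
$$\ell(t)-\pi^{-1}\ell(t^p)\in\mathbf Z_p[[t]]$$
for some prime element $\pi$ of $\mathbf Z_p$. Second, every series in $t\,\mathbf Q_p[[t]]$ satisfying the same condition has the form $\ell(g(t))$ with $g\in t\,\mathbf Z_p[[t]]$.

The polynomial
$$h(t)=(1+t)^{u^2}-(1+u)(1+t)^u+u(1+t)$$
is divisible by $t^2$, and $h(\zeta-1)=\theta_0\zeta$. On a closed disc of radius less than $1$ we have $|(1+t)^{p^j}-1|=O(p^{-j})$. Hence the series
$$F(t)=\sum_{j\ge0}\pi^{-j}\,h\big((1+t)^{p^j}-1\big)$$
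converges uniformly on each such disc. It satisfies $F(t)-\pi^{-1}F((1+t)^p-1)=h(t)$.

The derivative of each term has integral coefficients, so $F'\in\mathbf Z_p[[t]]$. Since $p^i/i\in p\mathbf Z_p$ for all $i\ge1$, Taylor's formula gives
$$F((1+t)^p-1)-F(t^p)\in p\,\mathbf Z_p[[t]].$$
Thus $F(t)-\pi^{-1}F(t^p)$ is integral, and $F=\ell\circ g$. Take $P=g(\zeta-1)$. In $F(\zeta-1)$ the term with $j=0$ is $\theta_0\zeta$, and the other terms lie in $\mathbf Q_p(\zeta^p)$. ∎

**2.5. Proof of Theorem 2.1.2.** Take $T=T(E)$, $z=z_{\beta_E}$, $y=y(T)$ and $\mathcal L=\mathcal L(E,\varepsilon)$. Then $T_\varepsilon=T(B)$, and the local Tate pairing at $p$ defines a map $\mathbf H(T_\varepsilon)\to Z(B)$.

Its composite with $Z(B)\to X(B)$ is zero. Indeed, the local pairings of two global classes add up to zero, and a Selmer class is trivial at all places other than $p$.

(A) *Pairing with local points.* Let $n\ge1$ and $m=n+v_p(2p)$. Then $k'=\mathbf Q_p(\mu_{p^m})$ has group $\Delta$ over $k_n$, and $B$ is identified with $E$ over $k'$. Take the point $P$ of 2.4.2 for $\zeta=e^{2\pi i/p^m}$, and let $Q\in B(k_n)$ be its trace on $B$. Define a $\Lambda$-linear map
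$$\Psi_n:Z(B)\to\mathbf Z_p[U_n],\qquad x\mapsto\sum_{\sigma\in U_n}x(\sigma Q)\,\sigma,$$
and extend it by linearity to $\mathbf Q\otimes Z(B)$.

Let $\psi$ be a faithful character of $U_n$. Then $\chi=\varepsilon\psi$ is primitive modulo $p^m$. Restriction and trace are adjoint, so the definition of $y$ and 2.2.1(i) give
$$\psi(\Psi_n(y))=\frac12\sum_{\sigma\in(\mathbf Z/p^m)^\times}\chi(\sigma)\,\langle z,\sigma P\rangle_{k'}.$$
By the definition of the dual exponential, $\langle z,P'\rangle_{k'}=\pm\mathrm{Tr}_{k'/\mathbf Q_p}(e_m\log_\omega P')$, with a fixed sign. Therefore
$$\psi(\Psi_n(y))=\pm\frac12\Big(\sum_\sigma\bar\chi(\sigma)\,\sigma e_m\Big)\Big(\sum_\sigma\chi(\sigma)\,\sigma\log_\omega P\Big).$$
The first sum is $L(f,\bar\chi,1)/\Omega^s(E)$. The second is $\psi(\theta_0^*)\,\tau(\chi)$, because elements of $\mathbf Q_p(\zeta^p)$ contribute nothing for primitive $\chi$.

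By (1.5), the elements $\Psi_n(y)$ and $\pm\alpha^m\theta_0^*\mathcal L$ agree at all faithful characters of $U_n$. The other characters vanish on $[u]^{p^{n-1}}-1$. Hence in $\mathbf Q_p[U_n]$ we have
$$\big([u]^{p^{n-1}}-1\big)\,\Psi_n(y)=\pm\alpha^m\big([u]^{p^{n-1}}-1\big)\,\theta_0^*\,\mathcal L.\tag{2.3}$$

(B) *Divisibility.* By 2.3.2 we can choose $\theta_1\in\Lambda\setminus p\Lambda$ with $\theta_1y\in\mathbf H(T_\varepsilon)$. Let $\bar y$ be the image of $\theta_1y$ in $Z(B)$. We claim that for $j\ge0$,
$$\bar y\in p^jZ(B)_R\quad\Longrightarrow\quad\mu(\mathcal L)\ge j.\tag{2.4}$$

We may assume $\mathcal L\ne0$. Choose $\theta_2\in\Lambda\setminus p\Lambda$ with $\theta_2\bar y\in p^jZ(B)$. Write
$$\theta_2\theta_1\theta_0^*\mathcal L=p^{\mu(\mathcal L)}\theta,\qquad\theta\in\Lambda\setminus p\Lambda.$$
By (2.3), the image of $p^{\mu(\mathcal L)}([u]^{p^{n-1}}-1)\theta$ lies in $p^j\mathbf Z_p[U_n]$ for all $n\ge1$.

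Put $t=[u]-1$, so that $\mathbf F_p[U_n]=\mathbf F_p[t]/(t^{p^n})$. Modulo $p$, the series $\theta$ is a unit times $t^\lambda$ for some $\lambda$. So $([u]^{p^{n-1}}-1)\theta$ is nonzero in $\mathbf F_p[U_n]$ as soon as $p^{n-1}+\lambda<p^n$. This proves (2.4).

(C) *Conclusion.* The case $j=0$ of (2.4) shows that $\mathcal L\in\Lambda$. Since $Z(B)_R$ is cyclic, (2.4) also shows that $Z(B)_R/R\bar y$ has length at most $\mu(\mathcal L)$. Finally, $\bar y$ maps to zero in $X(B)$, so the inequality follows from (2.1). ∎

**2.6. The fine Selmer group.** The following lemma is due to Coates and Sujatha for odd $p$ ([CS], §3). We repeat their argument in order to include $p=2$.

**2.6.1. Lemma.** *If $B[p]$ is not absolutely irreducible, then $\mu(Y(B))=0$.*

**Proof.** Put $F=\mathbf Q(B[p],\mu_{2p})$. For $p=2$ the Galois image on $B[2]$ is a proper subgroup of $S_3$, so $F$ is abelian. For odd $p$, complex conjugation has distinct eigenvalues on $B[p]$, so $B[p]$ is reducible. Then $F$ is a cyclic extension of degree $1$ or $p$ of an abelian field.

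The classical cyclotomic $\mu$-invariant vanishes for abelian fields [FW]. For odd $p$, its vanishing passes to Galois $p$-extensions [Iw]. Hence the group of everywhere unramified homomorphisms $G_{F\mathbf Q_\infty}\to B[p]$ is finite.

Let $A\subset H^1_S(\mathbf Q_\infty,B[p])$ be the preimage of the fine Selmer group, where $S$ contains $p$, $\infty$ and the bad primes of $B$. It maps onto the $p$-torsion of that group. There are finitely many finite places of $\mathbf Q_\infty$ above $S$. At each of them, the kernel of the local map $H^1(B[p])\to H^1(B[p^\infty])$ is finite. So a subgroup of finite index in $A$ is trivial at all these places.

Restriction to the totally imaginary field $F\mathbf Q_\infty$ has finite kernel, and it sends this subgroup to everywhere unramified homomorphisms. Thus $A$ is finite, and so is $Y(B)/pY(B)$. ∎

**2.7. Proof of Theorem 2.1.1.** The hypothesis on $E[p]$ is preserved by isogenies and by quadratic twists. So for a $p$-ordinary isogeny class, 1.3.1, 2.1.2 and 2.6.1 give
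$$\mu(\mathcal L(E_1,\varepsilon))=0,\qquad\mu(X(E_1\otimes\varepsilon))=0\tag{2.5}$$
for both characters $\varepsilon$.

(A) *Proof of (i).* If $X(E)$ is torsion, then $E$ is not potentially supersingular at $p$ ([Gr], Theorem 1.7). In characteristics 2 and 3 the only supersingular invariant is $0=1728$. Hence $v_p(j)\le0$, where $j=j(E)$.

If $v_p(j)<0$, then over $\mathbf Q_p$ the curve $E$ is a quadratic twist of a Tate curve. If $v_p(j)=0$, it is a quadratic twist of
$$y^2+xy=x^3-\frac{36x+1}{j-1728}.$$
This curve has discriminant $j^2/(j-1728)^3$, so it has good ordinary reduction.

Every quadratic character of $G_{\mathbf Q_p}$ is an unramified character times a quadratic character of $\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)$. Hence $E=E^\circ\otimes\chi$, where $E^\circ$ is $p$-ordinary, $\chi^2=1$, and $\chi$ has $p$-power conductor.

Put $E'=E_1^\circ\otimes\chi$, where $E_1^\circ$ is the $X_1$-optimal curve in the class of $E^\circ$. It is isogenous to $E$ over $\mathbf Q$. Over $\mathbf Q_\infty$ it is isomorphic to $E_1^\circ\otimes\varepsilon$ with $\varepsilon=\chi|_\Delta$. By (2.5), $X(E')$ is finitely generated over $\mathbf Z_p$.

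(B) *Proof of (ii).* The first assertion is contained in (2.5). By (2.5), 2.1.2 and 2.6.1,
$$\mu(X(E))\le\mu(\mathcal L(E,1))=v_p\big(\Omega^+(E_1)/\Omega^+(E)\big).$$
In particular $X(E)$ is torsion. Greenberg proved the lower bound $m(E)\le\mu(X(E))$ ([Gr], Proposition 5.7 for odd $p$ and Proposition 5.13 for $p=2$). It remains to show that $\mu(\mathcal L(E,1))\le m(E)$.

Choose a cyclic isogeny $E\to E_1$ over $\mathbf Q$. Let $\Phi$ be the $p$-part of its kernel, of order $p^k$. Let $p^a$ and $p^b$ be the orders of the largest ramified subgroup and the largest odd subgroup of $\Phi$. Since $\Phi$ is cyclic, its subgroup of order $p^{\min(a,b)}$ is stable, ramified and odd.

The Néron differential of $E_1$ pulls back to $c\omega$ with $c\in\mathbf Z$. The induced isogeny of formal groups of height one has kernel of order $p^a$, so $v_p(c)=a$.

Multiplication by $c$ embeds the Néron lattice of $E$ into that of $E_1$. The $p$-part of the index is $p^k$. On the purely imaginary sublattices it is $p^b$, so on the real projections it is $p^{k-b}$. Therefore
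$$\mu(\mathcal L(E,1))=a+b-k\le\min(a,b)\le m(E).$$

Finally, no elliptic curve over $\mathbf Q$ has a rational cyclic subgroup of order 32. One of order 27 occurs only for $j=-2^{15}\cdot3\cdot5^3$, and such a curve is potentially supersingular at 3 (see [Ke]). This gives the stated bounds. ∎

## §3. Earlier results and the remaining cases

**3.1. Curves with a $p$-isogeny.** The first examples with $\mu>0$ are due to Mazur [Ma]. Greenberg accounted for them by the lower bound $m(E)\le\mu$. Theorem 2.1.1(ii) says that at the Eisenstein primes 2 and 3 this bound is always attained.

Greenberg also proved that $\mu=0$ when the kernel of a $p$-isogeny has exactly one of the two properties "ramified" and "odd" ([Gr], Propositions 5.10 and 5.14; see also [GV]). In that situation the problem reduces to the Iwasawa theory of abelian fields.

When the kernel has neither property, the answer depends on the extension class of $E[p]$, and not only on its two characters. Trifković [Tr] obtained infinite families with $\mu=0$ in this case for $p=3$ and $5$. Bellaïche and Pollack [BP] computed $\mu$-invariants in certain Eisenstein Hida families.

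**3.2. Sources of the method.** The special role of $E_1$ and of the lattice $\Pi_1$ was recognized by Stevens [St]. Generation of homology by modular symbols with prime power denominators, and its bearing on $L$-values modulo primes, is studied by Kim and Sun [KS] and in [Pr1]. Criteria for $\mu=0$ in terms of modular symbols at a finite layer appear in [Pr2]. The passage from twists of $p$-power conductor to a congruence subgroup, through matrices over $\mathbf Z[1/p]$, has a precedent in the converse theorem of Piatetski-Shapiro [PS].

For odd $p$, the integrality of zeta elements throughout an isogeny class is due to Wuthrich [Wu], who deduced the integral divisibility in the main conjecture for reducible $E[p]$. The argument in 2.2–2.5 treats only $\mu$-invariants, but it includes $p=2$. The use of explicit formal points to recover $p$-adic $L$-functions from zeta elements follows Kurihara [Ku] and Kobayashi [Ko].

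**3.3. Absolutely irreducible $E[p]$.** Neither 1.3.1 nor 2.1.2 assumes reducibility. So for every $p$-ordinary curve with $p\le3$ they give
$$\mu(\mathcal L(E_1,1))=0,\qquad\mu(X(E_1))=\mu(Y(E_1)).$$
For these curves Greenberg's conjecture thus reduces to Conjecture A of [CS], which predicts $\mu(Y)=0$. We do not treat that conjecture in the absolutely irreducible case.

**3.4. The problem of larger primes.** Theorem 1.2.1 holds for all $p$, but it concerns the measure on the whole of $\mathbf Z_p^\times$. For $p\ge5$ it does not exclude cancellation in the sum over $\Delta/\pm1$ that defines $\mathcal L(E,1)$. At $p=5$, statements 1.3.1, 2.1.2 and 2.6.1 give only the following alternative.

**3.4.1. Corollary.** *Let $E$ be $5$-ordinary, with a rational $5$-isogeny. Then $\mu=0$ at $p=5$ for at least one of the two curves $E_1$ and its twist by $\mathbf Q(\sqrt5)$.*

To separate the two cases one would have to compare the symbols $\{\infty,a/p^m\}$ and $\{\infty,\delta a/p^m\}$ for an irrational root of unity $\delta\in\mathbf Z_p$. The argument of §1 gives no relation between them.
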